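\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Den}{\mathrm{Den}}
\newcommand{\pDen}{\partial\mathrm{Den}}
\newcommand{\Exc}{\mathrm{Exc}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Herm}{\mathrm{Herm}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
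\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\sF}{\mathscr F}
\newcommand{\bY}{\mathbb Y}
\newcommand{\bX}{\mathbb X}
\newcommand{\kb}{\bar\kappa}
\newcommand{\OFb}{O_{\breve F}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bs}{\mathbf s}
\newcommand{\bx}{\mathbf x}
\newcommand{\fm}{\mathfrak m}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A Kudla--Rapoport formula for Kr\"amer models of arbitrary polarization type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lambda$ be any integral hermitian lattice over any ramified quadratic extension of $p$-adic fields. We compute the arithmetic intersection numbers of special cycles on the Kr\"amer model of level $\Lambda$. They are the derived local densities of $\Lambda$, corrected by the central values attached to the lattices of larger volume, with coefficients given by a triangular linear system. The same coefficients give all mixed intersection numbers with the cycles of the dual lattice. For $\Lambda$ unimodular and $p$ odd we recover the theorem of He, Li, Shi and Yang, by a proof that evaluates no local density.
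\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Kudla's arithmetic Siegel--Weil formula \cite{Ku} predicts that intersection numbers of special cycles on Shimura varieties are Fourier coefficients of derivatives of Eisenstein series. At a finite place, this amounts to comparing intersection numbers on a Rapoport--Zink space with derivatives of local densities. For unitary groups at an inert prime with self-dual level, the comparison was conjectured by Kudla--Rapoport \cite{KR2} and proved by Li--Zhang \cite{LZ}. When the reduction is bad, the derivative has to be corrected by central values \cite{KR1}, and much of the problem is to find the correction.

This has been done for one family of lattices at a time. At inert primes, vertex lattices are treated by Cho \cite{Cho}, Cho--He--Zhang \cite{CHZ} and Luo \cite{Lu}; Iwahori levels and Hecke translates are studied in \cite{CHLZ} and \cite{Ho2}. At odd ramified primes, Li--Liu \cite{LL} and Yao \cite{Ya} treat the lattices with good reduction. Unimodular lattices give Kr\"amer's model \cite{Kr}, for which the formula was conjectured by He--Shi--Yang \cite{HSY} and proved by He--Li--Shi--Yang \cite[Theorem 1.3]{HLSY}. He--Luo--Shi \cite{HLS} construct regular models for other vertex lattices. For the geometry at $p=2$ in rank two, see Kirch \cite{Ki}.

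We extend the theorem of \cite{HLSY} to every integral lattice, and determine the correction exactly. There is no condition on the Jordan type, so the level can be arbitrarily deep. There is also no condition on $p$ or on the base field.

\subsection{The Kudla--Rapoport formula for an arbitrary lattice}
Let $F_0$ be a finite extension of $\mathbb Q_p$ with ring of integers $O_0$ and residue field $\mathbb F_q$. Let $F/F_0$ be a ramified quadratic extension with uniformizer $\pi$, and put $\delta=\pi-\bar\pi$. Let $V$ and $V'$ be the two hermitian spaces of dimension $n\ge1$, in either order. We write $h(x)=(x,x)$. For a lattice $N$ with dual $N^\sharp$, put
\[\vol(N)=[N^\sharp:N]^{-1/2}.\]
We say that $N$ is \emph{integral} if $N\subset N^\sharp$, and that it has \emph{integral norm} if $h(N)\subset O_0$.

Fix an integral lattice $\Lambda\subset V'$. The \emph{Kr\"amer model} $\cN_\Lambda$ (Definition \ref{def:N}) is the flat model of the Rapoport--Zink space of level $\mathrm U(\Lambda)$ obtained by imposing Kr\"amer's condition on the universal formal module and on its dual. Its space of special quasi-homomorphisms is $V$, and each nonzero $x\in V$ defines a Cartier divisor $\cZ(x)$. For a lattice $L\subset V$ with basis $x_1,\dots,x_n$, put
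\[\Int_\Lambda(L)=\chi\bigl(\cN_\Lambda,\cO_{\cZ(x_1)}\otimes^{\mathbb L}\cdots\otimes^{\mathbb L}\cO_{\cZ(x_n)}\bigr).\]
This integer depends only on $L$. We do not claim that $\cN_\Lambda$ is regular, but every flat model dominating it gives the same number (Remark \ref{rem:model}).

Let $H=\langle e,f\rangle$ be the hyperbolic plane with $h(e)=h(f)=0$ and $(e,f)=\delta^{-1}$. Let $\Den(\Lambda,L,X)$ be the polynomial whose value at $X=q^{-2k}$ is the local density $\Den(\Lambda\perp H^k,L)$. For lattices $L,N\subset V$, put
\[\Den'_\Lambda(L)=\frac{-2\,\frac{d}{dX}\big|_{X=1}\Den(\Lambda,L,X)}{\Den(\Lambda,\Lambda)},\qquad \Den_N(L)=\frac{\Den(N,L)}{\Den(N,N)}=\#\{N'\supset L: N'\cong N\}.\]

\begin{definition}\label{def:pDen}
Let $\mathscr C(\Lambda)$ be the finite set of isometry classes of lattices $N\subset V$ that have integral norm and satisfy $\vol(N)>\vol(\Lambda)$. Define
\[\pDen_\Lambda(L)=\Den'_\Lambda(L)+\sum_{N\in\mathscr C(\Lambda)}c_N\Den_N(L),\]
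where the $c_N\in\mathbb Q$ are determined by the equations $\pDen_\Lambda(N)=0$ for $N\in\mathscr C(\Lambda)$. When the classes are ordered by volume, this system is unitriangular.
\end{definition}

\begin{theorem}\label{thm:main}
For every integral lattice $\Lambda\subset V'$ and every lattice $L\subset V$,
\[\Int_\Lambda(L)=\pDen_\Lambda(L).\]
\end{theorem}

For $p$ odd and $\Lambda$ unimodular, only the duals of vertex lattices have $c_N\ne0$, and Theorem \ref{thm:main} is the theorem of \cite{HLSY}; see Remark \ref{rem:HLSY}.

\subsection{Mixed intersections and a closed formula}
The dual formal module gives a second family of divisors $\cZ^\vee(x)$. Subtracting from $\cZ^\vee(x)$ one copy of each exceptional divisor that it contains, we obtain an effective divisor $\cY(x)$; see \eqref{eq:Y}. Write
\[\cZ_+=\cZ,\qquad\cZ_-=\cY,\qquad N_+=N,\qquad N_-=N^\sharp.\]
Let $\bs\in\{\pm\}^n$ have $|\bs|$ minus signs, and let $\bx=(x_1,\dots,x_n)$ be a basis of $V$. Let $\Int_\bs(\bx)$ be the intersection number of the divisors $\cZ_{s_i}(x_i)$. Let $\Den'_\bs(\bx)$ be the normalized derived density in which $x_i$ is sent into $(\Lambda\perp H^k)_{s_i}$ (\S\ref{ss:dens}). The corresponding central values are
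\[\Den_{N,\bs}(\bx)=\#\{N'\subset V: N'\cong N,\ x_i\in N'_{s_i}\text{ for all }i\}.\]

\begin{theorem}\label{thm:mixed}
With the coefficients of Definition \ref{def:pDen},
\[\Int_\bs(\bx)=\Den'_\bs(\bx)+\sum_{N\in\mathscr C(\Lambda)}c_N\Bigl(-\frac{\vol N}{\vol\Lambda}\Bigr)^{|\bs|}\Den_{N,\bs}(\bx).\]
\end{theorem}

One can also eliminate both $H$ and the linear system from Theorem \ref{thm:main}. Let $\psi$ be an additive character of $F_0$ of conductor $O_0$. Let $[\Lambda]$ be the compact open set of Gram matrices of $\Lambda$ in the space $\Herm_n$ of hermitian matrices. Let $dS$ and $db$ be Haar measures on $\Herm_n$ that are dual for $\psi(\tr bS)$.

\begin{corollary}\label{cor:closed}
Let $T_N$ denote a Gram matrix of $N$. Then
\[\Int_\Lambda(L)=2\sum_{\substack{N\supset L\\ \vol N\le\vol\Lambda}}\ \int_{\Herm_n}\val(\det b)\int_{[\Lambda]}\psi\bigl(\tr b(S-T_N)\bigr)\,dS\,db.\]
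\end{corollary}

\subsection{Strategy of the proof}
We prove Theorem \ref{thm:mixed} for all $\bs$ at once. Fix $n-1$ of the vectors and take the Fourier transform in the remaining one. On both sides of the formula, this changes a sign $s_i$ from $+$ to $-$, up to an error term. We compute the two error terms and find that they are equal (Theorems \ref{thm:geo} and \ref{thm:an}). It follows that $\Int_\Lambda-\Den'_\Lambda$ is a finite combination of functions $\Den_N$. After $n$ transforms, each $N$ is replaced by $N^\sharp$. When all signs are $-$, both sides vanish on lattices of volume at least $\vol(\Lambda^\sharp)$. Hence only lattices with $\vol N>\vol\Lambda$ occur. Since $\Int_\Lambda$ vanishes on such lattices, the coefficients are those of Definition \ref{def:pDen}.

The decomposition into horizontal and vertical parts, the Fourier transform of the vertical part, and the use of an uncertainty principle come from \cite{LZ}. A Fourier duality between two families of divisors appears in the work of Z.~Zhang \cite{Zh} at inert vertex levels. Integration along a hyperplane is used as in \cite{HLSY}. The deformation theory of \S\ref{ss:div} follows Howard \cite{Ho1}. The horizontal computation rests on Gross \cite{Gr} and Gross--Keating \cite{GK}, and its kernel resembles that of Q.~Li \cite{Li}. Our contribution is the exact functional equation for an arbitrary lattice, horizontal part included, together with the observation that volumes alone then determine the correction.

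\subsection{Notation and terminology}\label{ss:not}
\begin{itemize}
\item We put $\pi_0=\pi\bar\pi$, and define $d\ge1$ by $\delta O_F=\pi^dO_F$. Then $\Tr(\delta^{-1}O_F)=O_0$ and $\Tr(\delta O_F)=\pi_0^dO_0$. The quadratic character $\chi$ of $F/F_0$ has conductor $\pi_0^d$. On $F_0$ we normalize $\val(\pi_0)=1$ and $|\cdot|=q^{-\val}$.
\item $\breve F$ is the completed maximal unramified extension of $F$, and $\kb$ is its residue field. The letter $K$ denotes a finite extension of $\breve F$, with valuation normalized by $v(\pi)=1$.
\item Each hermitian space carries the Haar measure $\vol$. The Fourier transform $\sF$ has kernel $\psi(\Tr\delta^{-1}(x,y))$, so that $\sF\one_N=\vol(N)\one_{N^\sharp}$. We write
\[\widehat f=\vol(\Lambda)^{-1}\sF f.\]
\item We fix $a\ge0$ with $\pi^a\Lambda^\sharp\subset\Lambda$.
\item $V^\flat$ denotes a nondegenerate hyperplane of $V$, and $W$ its orthogonal complement. We identify $V'=V^\flat\perp W'$, where $W'$ is the hermitian line not isometric to $W$.
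\item A lattice of integral norm satisfies $N\subset\delta^{-1}N^\sharp$. Such lattices of volume bounded below therefore form finitely many isometry classes. Also, only finitely many lattices $N$ contain a given lattice of $V^\flat$ and satisfy given bounds on $h(N)$ and $1/\vol N$, since their projections to $V^\flat$ and to $W$ are bounded.
\item By \emph{M\"obius inversion} we mean that $f(L)=\sum_{N\supset L}c(N)$ determines $c(N)$ as a universal finite combination of the $f(N')$ with $N\subset N'\subset\pi^{-1}N$.
\end{itemize}

\section{Kr\"amer models and special cycles}

\subsection{Rapoport--Zink spaces}
We use Dieudonn\'e theory, duality, and Grothendieck--Messing theory for square-zero thickenings, for strict formal $O_0$-modules \cite{Fa}, \cite{ACZ}, \cite[\S3]{KRZ}. For $F_0=\mathbb Q_p$ these are the classical theories. For their use when $p=2$, see also \cite{Ki}.

Let $\cG$ be the Lubin--Tate module over $\OFb$ on whose Lie algebra $O_F$ acts through conjugation. Fix a principal polarization of $\cG$ as an $O_0$-module, and let $\bY$ be its special fiber. Let $\bX$ be the tensor product of $\bY$ with a lattice in $V$, with the induced quasi-polarization. Then $V=\Hom_{O_F}(\bY,\bX)_{\mathbb Q}$, with the form $(x,y)=y^*\circ x$. If $\iota$ is an $O_F$-action on $X$, we let $\alpha\in O_F$ act on $X^\vee$ by $\iota(\bar\alpha)^\vee$.

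Let $\cM$ be the formal scheme over $\Spf\OFb$ that classifies the following data.
\begin{enumerate}
\item A strict formal $O_0$-module $X$ with $O_F$-action, and an $O_F$-linear quasi-isogeny to $\bX$ modulo $\pi$. The quasi-polarization of $\bX$ is required to induce an isogeny $\lambda:X\to X^\vee$ of degree $[\Lambda^\sharp:\Lambda]$.
\item Subbundles $\cF\subset\Lie X$ and $\cF^\vee\subset\Lie X^\vee$ of corank one that satisfy Kr\"amer's condition: $O_F$ acts on the subbundle through conjugation, and on the quotient through the structure map.
\end{enumerate}
By \cite[Theorem 2.16]{RZ}, $\cM$ exists and is locally formally of finite type. On an affine open $\Spf R$, the universal object extends to $\Spec R$. Hence $\Hom_{O_F}(T_p\cG,T_pX)$ is a local system of hermitian lattices on $\Spec R[1/\pi]$, and its isometry class is locally constant.

\begin{definition}\label{def:N}
The \emph{Kr\"amer model} $\cN_\Lambda\subset\cM$ is obtained by gluing the schematic closures of the open and closed subschemes of $\Spec R[1/\pi]$ on which this lattice is isometric to $\Lambda$.
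\end{definition}

Thus $\cN_\Lambda$ is flat, and $\mathrm U(V)$ acts on it. If $\Lambda$ is unimodular, flatness forces $\cF^\vee=\lambda(\cF)$. If moreover $p$ is odd, then $\cN_\Lambda$ is the space of \cite{HLSY}, because that space is flat and $V'$ contains only one class of unimodular lattices.

Write $\breve V=V\otimes_F\breve F$, and similarly for lattices. Let $\tau$ be the Frobenius of $\breve V$. For $z\in\cN_\Lambda(\kb)$, the $\OFb$-linear maps from the Dieudonn\'e module of $\bY$ to that of $X_z$ form a lattice $M_z\subset\breve V$. The lattice of $X_z^\vee$ is $M_z^\sharp$, and
\begin{equation}\label{eq:dieu}
M_z\subset M_z^\sharp,\qquad\vol M_z=\vol\Lambda,\qquad\Lie X_z=M_z/\pi\tau^{-1}M_z.
\end{equation}
Here volumes over $\breve F$ are defined by lengths. Since $\iota(\pi)$ kills $\cF$, the lattice $M_z\cap\tau^{-1}M_z$ has colength at most one in $M_z$. The next lemma is a form of \cite[Proposition 4.1]{RTW} that needs no polarization.

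\begin{lemma}\label{lem:vertex}
Put $N_z=M_z\cap V$ and $N^z=(M_z^\sharp\cap V)^\sharp$. Then $\breve N_z\subset M_z\subset\breve N^z$ and $\pi N^z\subset N_z$.
\end{lemma}

\begin{proof}
Let $T_j=M_z+\dots+\tau^jM_z$, and let $m$ be minimal such that $T_m$ is $\tau$-stable. Then $T_m=\breve N^z$ and $\bigcap_l\tau^lM_z=\breve N_z$. We may assume $m>0$. Each $T_j/T_{j-1}$ with $1\le j\le m$ has length one, so $T_j\cap\tau T_j=\tau T_{j-1}$ for $1\le j<m$. Therefore
\[\pi T_m\subset\bigcap_l\tau^lT_{m-1}=\dots=\bigcap_l\tau^lT_0.\qedhere\]
\end{proof}

\subsection{Special divisors}\label{ss:div}
Let $D(X)$ be the de Rham realization of $X$, so that $\Lie X=D(X)/\Fil(X)$. It is locally free of rank $n$ over $O_F\otimes_{O_0}\cO$. Let $\varepsilon=\iota(\pi)-\bar\pi$. Then $\varepsilon D(X)$ and $\varepsilon D(X^\vee)$ are subbundles of rank $n$, and each is the annihilator of the other. Applying $\varepsilon$ to the inverse image of $\cF$ gives a subbundle
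\[\cW\subset\Fil(X)\cap\varepsilon D(X)\]
of rank $n-1$, with $\varepsilon D(X)/\cW\cong\Lie X/\cF$. Define $\cW^\vee$ in the same way for $X^\vee$. Let $\cL\subset\Lie X$ be the annihilator of $\cW^\vee$, and let $\cL'\subset\Lie X^\vee$ be the annihilator of $\cW$. These are line subbundles, and
\[\varepsilon\Lie X\subset\cL,\qquad\varepsilon\Lie X^\vee\subset\cL'.\]

For $x\in V$, let $\cZ(x)$ and $\cZ^\vee(x)$ be the closed formal subschemes of $\cN_\Lambda$ on which $x$ extends to a homomorphism $\cG\to X$, respectively $\cG\to X^\vee$. We use the same notation for subsets of $V$. Let $\Exc$ be the locus where $\varepsilon\Lie X=0$. Equivalently, $\Fil(X)=\varepsilon D(X)$ there, a condition that is symmetric in $X$ and $X^\vee$.

On the generic fiber, the framing identifies $\varepsilon D(X)$ with $V\otimes_F\cO$, and $\cW$ determines $\Fil(X)$. We use the following standard consequence of Grothendieck--Messing theory (cf.\ \cite[Proposition 5.17]{RZ}, whose proof does not involve the parity of $p$).
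\begin{enumerate}
\item[(P)] The map given by $\cW$, from the generic fiber of $\cM$ to the projective space of hyperplanes in $\breve V$, is \'etale. On the generic fiber of $\cN_\Lambda$, the cycles $\cZ(x)$ and $\cZ^\vee(x)$ are open and closed in the locus $x\in\cW$.
\end{enumerate}
In particular the completed local rings of $\cN_\Lambda$ at closed points have dimension $n$. Also $\pi^a\lambda^{-1}$ is a homomorphism on $\cN_\Lambda$: by Tate's theorem this holds at all $O_K$-points, and these are schematically dense. Hence
\begin{equation}\label{eq:incl}
\cZ(x)\subset\cZ^\vee(x)\subset\cZ(\pi^ax).
\end{equation}

\begin{lemma}\label{lem:div}
\begin{enumerate}
\item For $x\ne0$, the cycles $\cZ(x)$ and $\cZ^\vee(x)$ are Cartier divisors, with normal bundles $\cL$ and $\cL'$.
\item $\Exc$ is a Cartier divisor with normal bundle $\cL\otimes\cL'$. It is the disjoint union of the possibly empty divisors
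\[\Exc_N=\cZ(N)=\cZ^\vee(N^\sharp),\]
where $N\subset V$ runs over the lattices with $\vol N=\vol\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $I$ be the ideal of $\cZ(x)$. Modulo $I^2$, the element $x$ induces an $O_F$-linear map $D(\cG)\to D(X)$. The free rank one module $\Fil(\cG)=\varepsilon D(\cG)$ then maps to $\cL\subset\Lie X$, and the vanishing of this map defines $\cZ(x)$. So $\cL^{-1}$ surjects onto $I/I^2$, and $I$ is locally principal. A local generator is a nonzerodivisor by flatness and (P). The same argument applies to $X^\vee$.

(2) $\Exc$ is the zero scheme of $\varepsilon:\Lie X/\cF\to\cL$. Its ideal contains $\delta$, because $\varepsilon$ acts on $\Lie X/\cF$ by $\delta$. So it is Cartier. On it we have $\Lie X/\cF\cong\Fil(X)/\cW\cong\cL'^{-1}$, which gives the normal bundle.

At $z\in\Exc(\kb)$ the lattice $M_z$ is $\tau$-stable, say $M_z=\breve N$. Since $\Fil(X)=\varepsilon D(X)$ on $\Exc$, there is no obstruction to lifting the elements of $N$ near $z$. Conversely, on $\cZ(N)$ the isogeny $\cG\otimes N\to X$ has degree one, so $\varepsilon\Lie X=0$. The same holds for $X^\vee$ and $N^\sharp$.
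\end{proof}

By the lemma, the following Cartier divisor is effective:
\begin{equation}\label{eq:Y}
\cY(x)=\cZ^\vee(x)-\sum_{N:\,x\in N^\sharp}\Exc_N.
\end{equation}

\begin{lemma}\label{lem:suppgeo}
Let $L\subset V$ be a lattice with basis $x_1,\dots,x_n$.
\begin{enumerate}
\item If $\bigcap\cZ(x_i)\neq\emptyset$, then $L$ is integral and $\vol L\le\vol\Lambda$.
\item If $\cY(x)\cap\cY(y)\ne\emptyset$, then $(x,y)\in\pi^{-a}O_F$.
\item If $\bigcap\cY(x_i)\neq\emptyset$, then $\vol L<\vol\Lambda^\sharp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Everything except the strictness in (3) follows from \eqref{eq:dieu} and $\pi^aM_z^\sharp\subset M_z$. If $\vol L=\vol\Lambda^\sharp$, the ideals of the $\cZ^\vee(x_i)$ generate the invertible ideal of $\Exc_{L^\sharp}$. The ideals of the $\cY(x_i)$ then generate the unit ideal.
\end{proof}

\subsection{Horizontal and vertical part}
Let $x_1,\dots,x_{n-1}$ be a basis of a nondegenerate hyperplane $V^\flat$, and fix signs $s_1,\dots,s_{n-1}$. Put
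\begin{equation}\label{eq:S}
\cZ^\flat=\bigcap_{i<n}\cZ_{s_i}(x_i),\qquad\mathscr S=\{\Lambda'\subset V^\flat\perp W':\ \Lambda'\cong\Lambda,\ x_i\in\Lambda'_{s_i}\text{ for }i<n\}.
\end{equation}
The set $\mathscr S$ is finite.

Let $\cG'$ be $\cG$ with the conjugate $O_F$-action, and let $B=\End_{O_0}(\bY)_{\mathbb Q}$, the quaternion division algebra over $F_0$. The $O_F$-linear quasi-homomorphisms $\bY\to\cG'_{\kb}$ form the conjugate-linear part $B^-$ of $B$, with the reduced norm as hermitian form. On rational Tate modules one obtains the conjugate-linear part of the split algebra $\End_{F_0}(F)$, with the determinant. These two hermitian lines are not isometric. After a common rescaling, we identify them with $W$ and $W'$.

By Tate's theorem, each lattice $\Lambda'\subset V^\flat\perp W'$ then defines a formal module $X_{\Lambda'}$ over some $O_K$. It is isogenous to $\cG^{n-1}\times\cG'$, and it is framed by $\bX$.

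\begin{proposition}\label{prop:structure}
\begin{enumerate}
\item The special fiber of $\cZ^\flat$ is a proper scheme.
\item The generic fiber of $\cZ^\flat$ is finite and reduced. Its geometric points are the $X_{\Lambda'}$ with $\Lambda'\in\mathscr S$, and the divisors $\cZ_{s_i}(x_i)$ are transversal there.
\item For every basis $\bx$ of $V$, the intersection $\bigcap_{i\le n}\cZ_{s_i}(x_i)$ is a proper scheme.
\end{enumerate}
\end{proposition}

\begin{proof}
For a lattice $N\subset V$, the special fiber of $\cZ(N)$ is projective, since it classifies isogenies of fixed degree from $\bY\otimes N$ together with subbundles. Its generic fiber is empty by (P). With \eqref{eq:incl}, this proves (3).

By \eqref{eq:incl} again, $\cZ^\flat\subset\cZ(L^\flat)$ for a lattice $L^\flat\subset V^\flat$. For $z\in\cZ^\flat(\kb)$, the lattice $N_z$ is integral, contains $L^\flat$, and has volume at least $q^{-n}\vol\Lambda$. There are finitely many such lattices, so the reduced locus of $\cZ^\flat$ is proper.

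For (1), it remains to show that every map $\Spf\kb[[t]]\to\cZ^\flat$ kills an ideal of definition. Let $X$ be the corresponding group over $\kb[[t]]$. Up to isogeny, its geometric generic fiber is the product of $\bY^{n-1}$ and a factor of $O_F$-rank one. So $X$ is isoclinic, and hence isogenous to a constant group \cite[(2.17)]{dJO}. The map therefore factors through the special fiber of some $\cZ(N)$, which is a scheme.

For (2), let $X$ be an $O_K$-point. As $L^\flat$ is nondegenerate, $X$ is isogenous to $(\cG\otimes L^\flat)\times X'$. Here $X'$ has $O_F$-rank one, and $O_F$ acts on $\Lie X'$ through the structure map. So $X'\cong\cG'$ by Lubin--Tate theory. Thus $X=X_{\Lambda'}$ for a unique $\Lambda'$, and $\Lambda'\in\mathscr S$. Conversely, for $\Lambda'\in\mathscr S$ there is exactly one choice of $\cF$ and $\cF^\vee$, namely the saturated eigenspaces. Transversality follows from (P).
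\end{proof}

For a quasi-compact closed formal subscheme $S\subset\cN_\Lambda$, let $G_0(S)$ be the Grothendieck group of coherent sheaves. Intersection with a Cartier divisor $Z$ with ideal $I$ is the homomorphism
\begin{equation}\label{eq:gysin}
G_0(S)\to G_0(S\cap Z),\qquad[\cE]\mapsto[\cE/I\cE]-[\cE[I]\otimes I/I^2],
\end{equation}
where $\cE[I]$ is the subsheaf killed by $I$.

\begin{lemma}\label{lem:inv}
The number $\Int_\Lambda(L)$ is independent of the basis of $L$. Each $\Int_\bs$ is a locally constant function on the set of bases of $V$.
\end{lemma}

\begin{proof}
Suppose that $S\subset\cZ(y)$. By Lemma \ref{lem:div}, the map \eqref{eq:gysin} for $Z=\cZ(x)$ or $Z=\cZ^\vee(x)$ does not change when $x$ is replaced by $x+y$. The same holds for $\cY(x)$. Indeed, the kernel of $\cO_{\cZ^\vee(x)}\to\cO_{\cY(x)}$ is the restriction of $\cL$ to $\sum_{x\in N^\sharp}\Exc_N$, and $y\in N^\sharp$ whenever $\Exc_N$ meets $S$.

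Hence $\Int_\Lambda$ is invariant under all elementary transformations over $O_F$. By \eqref{eq:incl}, $\Int_\bs$ is invariant under those with coefficients in $\pi^aO_F$. Together with the diagonal units, the latter generate an open subgroup of $\GL_n(O_F)$.
\end{proof}

\begin{lemma}\label{lem:decomp}
Modulo classes of closed points, the derived intersection of the $\cZ_{s_i}(x_i)$, $i<n$, is equal in $G_0(\cZ^\flat)$ to a finite sum
\[\sum_\xi[O_{K_\xi}]+\sum_Cm_C[\cO_C],\qquad m_C\in\mathbb Z.\]
Here $\xi$ runs over the points of the generic fiber, $K_\xi$ is the residue field of $\xi$, and the $C$ are smooth projective connected curves over $\kb$ mapping to $\cZ^\flat$.
\end{lemma}

\begin{proof}
Work on a quasi-compact neighborhood of $\cZ^\flat$. Measure the dimension of a coherent sheaf by its completed stalks at closed points. Let $\mathrm F_r\subset G_0$ be generated by the classes
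\[(1-[\mathcal P_1])\cdots(1-[\mathcal P_j])[\cE],\]
where the $\mathcal P_i$ are line bundles and $\dim\cE\le r+j$.

The map \eqref{eq:gysin} sends $\mathrm F_r$ to $\mathrm F_{r-1}$. Indeed, each $\cE$ has a finite filtration whose graded pieces are either killed by $I$ or have no $I$-torsion. On pieces of the first kind, the map is multiplication by $1-[I]$. On pieces of the second kind, it lowers the dimension. So our class lies in $\mathrm F_1$.

By Proposition \ref{prop:structure}, a coherent sheaf on $\cZ^\flat$ is filtered by sheaves on a proper $\kb$-scheme and a sheaf on a finite flat $\OFb$-scheme. On such schemes, multiplication by $1-[\mathcal P]$ lowers the dimension. Thus $\mathrm F_1$ is generated by points, curves and the $[O_{K_\xi}]$. The coefficient of $[O_{K_\xi}]$ is one by transversality.
\end{proof}

\begin{remark}\label{rem:model}
Let $f:\cN'\to\cN_\Lambda$ be proper and an isomorphism on generic fibers, with $\cN'$ flat. The cohomology sheaves of the cone of $\cO\to Rf_*\cO$ are $\pi$-power torsion, so they lie in $\mathrm F_{n-1}$. After $n$ intersections they contribute zero. The pullbacks of our divisors to $\cN'$ therefore have the same intersection numbers.
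\end{remark}

\section{Fourier transform: the geometric side}

\subsection{Vertical curves}

\begin{proposition}\label{prop:vert}
Let $C$ be a smooth projective connected curve over $\kb$ mapping to $\cN_\Lambda$. The functions $f_\pm(x)=\deg\cO(\cZ_\pm(x))|_C$ extend to Schwartz functions on $V$, and
\[\widehat{f_+}+f_-=0.\]
\end{proposition}

\begin{proof}
The pair $(N_z,N^z)$ takes finitely many values on $C$. Let $(N_1,N_2)$ be a value taken infinitely often. Since special cycles are closed, $C$ maps to $\cZ(x)$ exactly when $x\in N_1$, and to $\cZ^\vee(y)$ exactly when $y\in N_2^\sharp$. So $f_+$ is a function on $E=N_2/N_1$ and $f_-$ is a function on its dual $E^*=N_1^\sharp/N_2^\sharp$, both extended by zero. By Lemma \ref{lem:vertex}, $E$ is an $\mathbb F_q$-vector space.

If $E=0$, then $C$ maps to $\Exc_{N_1}$. Lemma \ref{lem:div} gives $f_+=\deg\cL\cdot\one_{N_1}$ and $f_-=-\deg\cL\cdot\one_{N_1^\sharp}$, as required. From now on assume $l=\dim E>0$.

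\emph{Step 1: reduction to linear algebra.} Write $E_C=E\otimes\cO_C$, and let $\Phi$ be its $q$-Frobenius. The map $E_C\to\Lie X$ given by $x\mapsto\Lie(\pi x)$ has kernel $\tau^{-1}M_z/\breve N_1$ at each point $z$. So its kernel $U$ is a subbundle, and $E_C/U$ is a subbundle of $\Lie X$. The rank $m$ of $U$ satisfies $q^m=\vol\Lambda/\vol N_1$. Thus, for a subspace $A\subset E$,
\begin{equation}\label{eq:finiteFT}
\widehat{\one_A}=q^{\dim A-m}\one_{A^\perp}.
\end{equation}
Generically $U$ contains no nonzero vector of $E$, and $U^\perp$ contains no nonzero vector of $E^*$. In particular $0<m<l$, and $U\cap\Phi U$ has generic rank $m-1$. The subbundle attached in the same way to $X^\vee$ is $U^\perp$.

For $x\in N_2$, the pullback of $\cZ(x)$ is the locus where $\pi x$ kills $\bY[\pi]=\Spec\kb[t]/t^q$. Choose local coordinates on $\bY$ and $X$ in which $\mu_{q-1}\subset O_0^\times$ acts linearly. Equivariance forces a homomorphism $\bY[\pi]\to X$ to be linear in $t$, so it vanishes if and only if its derivative does. Hence $\cZ(x)$ pulls back to the zero scheme of $x$ in $E_C/U$. Similarly $\cZ^\vee(y)$ pulls back to the zero scheme of $y|_U$.

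The endomorphism $\iota(\pi)$ factors as $X\to\bY\otimes N_2\to X$. The first arrow induces a map $\Lie X\to E_C$ whose image at $z$ is $M_z/\breve N_1$, so its image is $\Phi U$. Therefore $\Exc$ pulls back to the zero scheme of $\Phi U\to E_C/U$. Moreover
\[\cL|_C=(U+\Phi U)^{\rm sat}/U,\qquad\cL'|_C=\bigl(U/(U\cap\Phi U)\bigr)^{-1},\]
because these line subbundles are generically the images of $\varepsilon$.

\emph{Step 2: local multiplicities.} Work over the perfect closure of $\kb(C)$. A $\Phi$-stable subspace is defined over $\mathbb F_q$, so $U$ contains no nonzero one. Hence the dimensions of the spaces $U\cap\dots\cap\Phi^{-j}U$ drop by one until they reach zero. We obtain a vector $w$ such that $w,\Phi w,\dots,\Phi^{m-1}w$ is a basis of $U$. For $0\ne y\in E^*$ we have $\langle w,y\rangle\ne0$.

Fix $z\in C(\kb)$. Choose a basis $e_1,\dots,e_l$ of $E$ whose dual basis is adapted to the filtration of $E^*$ by $\ord_z\langle w,\cdot\rangle$. Number it so that the coordinates $w_i$ of $w$ have orders $a_1\le\dots\le a_l$. We may arrange that any given nonzero $x$ lies in the basis, or that any given nonzero $y$ lies in the dual basis. Put
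\[g_i=a_{i+1}-a_i,\qquad E_i=\langle e_1,\dots,e_i\rangle,\qquad A_j=\sum_{i\le j}q^{j-i}a_i.\]
When $g_i>0$, the subspace $E_i$ is independent of the choices.

The coordinates of $w\wedge\dots\wedge\Phi^{j-1}w$ are Moore determinants. By Moore's factorization into linear forms, the coordinate indexed by $i_1<\dots<i_j$ has order $\sum_\nu q^{j-\nu}a_{i_\nu}$. The least of these orders is $A_j$. Wedging $w\wedge\dots\wedge\Phi^{m-1}w$ with a basis vector $x$, or contracting it with a dual basis vector $y$, we find that the multiplicities of $\cZ(x)$ and $\cZ^\vee(y)$ at $z$ are
\[\ell_z(x)=\sum_{i=1}^mq^{m-i}g_i\one_{E_i}(x),\qquad\ell_z^\vee(y)=\sum_{i=m}^{l-1}g_i\one_{E_i^\perp}(y).\]
We use the same formulas at the origin. They give $\ell_z(0)=A_{m+1}-A_m-q^ma_1$ and $\ell^\vee_z(0)=a_l-a_m$.

The rational section $\Phi^mw$ has order $A_{m+1}-A_m$ in $\cL$, and order $qA_m-qA_{m-1}$ in $\Phi U/(U\cap\Phi U)$. The difference is $g_m$, and this is the multiplicity of $\Exc$ at $z$. If it is positive, then $U_z=E_m\otimes\kb$, so $z$ maps to the divisor $\Exc_N$ with $N/N_1=E_m$. Finally, the section $w$ of $\cL'^{-1}$ has order $A_m-qA_{m-1}=a_m$.

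\emph{Step 3: summation over $z$.} Let $\alpha_i$ be the sum of the numbers $a_i$ over all $z$. At the origin we have $f_+(0)=\deg\cL$ and $f_-(0)=\deg\cL'-\deg\Exc|_C$. So Step 2 gives
\[f_+=\sum_z\ell_z+q^m\alpha_1\one_{\{0\}},\qquad f_-=\sum_z\bigl(\ell_z^\vee-g_m\one_{E_m^\perp}\bigr)-\alpha_l\one_{\{0\}}.\]
By \eqref{eq:finiteFT},
\[\widehat{\ell_z}+\ell_z^\vee-g_m\one_{E_m^\perp}=\sum_{i=1}^{l-1}g_i\one_{E_i^\perp}.\]
The right side equals $\ord_z\langle w,y\rangle-a_1$ at $y\ne0$, and $a_l-a_1$ at $y=0$. A principal divisor has degree zero, so the sum over $z$ is $-\alpha_1+\alpha_l\one_{\{0\}}$. This cancels the contribution $\alpha_1-\alpha_l\one_{\{0\}}$ of the two remaining terms.
\end{proof}

\subsection{Horizontal points}
Fix $V^\flat$. The quadratic form $h(w)-h(w')$ on $W\oplus W'$ is anisotropic, so it is isometric to the reduced norm of $B$. For $i\in\mathbb Z$, let $B_i\subset W\oplus W'$ be the lattice on which this form has valuation at least $i$. It corresponds to $\fm^i$, where $\fm\subset O_B$ is the maximal ideal. The trace dual of $\fm^i$ is $\fm^{-1-i}$, so
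\begin{equation}\label{eq:Bdual}
B_i^\sharp=B_{d-1-i},\qquad\vol B_i=q^{d-1-2i}.
\end{equation}
For any lattice $\Lambda'\subset V'$, define
\begin{align*}
N_i(\Lambda')&=\{u+w\in V^\flat\perp W:\ u+w'\in\Lambda'\text{ and }(w,w')\in B_i\text{ for some }w'\in W'\},\\
g_i(\Lambda')&=\min\bigl(1,\,q^i\vol(\Lambda'\cap W')\bigr).
\end{align*}
Since $\vol(B_i\cap W')=q^{-i}$, we have
\begin{equation}\label{eq:Ki}
g_i(\Lambda')\one_{N_i(\Lambda')}(u+w)=q^i\int_{W'}\one_{\Lambda'}(u+w')\one_{B_i}(w,w')\,dw'.
\end{equation}
Take the Fourier transform of \eqref{eq:Ki}, using \eqref{eq:Bdual} and Plancherel's formula on $W'$. The result is
\begin{equation}\label{eq:Ndual}
N_i(\Lambda')^\sharp=N_{d-1-i}(\Lambda'^\sharp),\qquad g_i(\Lambda')\vol N_i(\Lambda')=g_{d-1-i}(\Lambda'^\sharp)\vol\Lambda'.
\end{equation}
Define a function on $V\setminus V^\flat$ by
\[G_{\Lambda'}=\sum_{i\in\mathbb Z}g_i(\Lambda')\one_{N_i(\Lambda')}.\]

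Let $\ell_{\Lambda'}(x)$ be the valuation of the ideal of $O_K$ that defines the locus where $x$ is a homomorphism $\cG\to X_{\Lambda'}$. Let $e_{\Lambda'}$ be the least valuation of a matrix entry of $\varepsilon$ on $\Lie X_{\Lambda'}$. The next proposition says that $\ell_{\Lambda'}$ is $G_{\Lambda'}$ truncated by volume.

\begin{proposition}\label{prop:hor}
Write $N_i=N_i(\Lambda')$ and $g_i=g_i(\Lambda')$. Then
\[\ell_{\Lambda'}=\sum_{i:\,\vol N_i\le\vol\Lambda'}g_i\one_{N_i},\qquad e_{\Lambda'}=\sum_{i:\,\vol N_i=\vol\Lambda'}g_i.\]
\end{proposition}

We first need a lifting formula of Gross--Keating type. Identify $T_p\cG$ with $O_F$. For $s\ge0$, let $\cG_s$ be the formal $O_0$-module isogenous to $\cG$ with Tate lattice $\delta(O_0+\pi_0^sO_F)$. This lattice has index $q^{d+s}$ in $O_F$, so $\Hom(\bY,\cG_{s,\kb})=\fm^{d+s}$. The following results of Gross \cite[Propositions 3.3 and 5.3]{Gr} hold for all $p$.
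\begin{itemize}
\item For $m\ge1$ we have $\End_{O_0}(\cG\bmod\pi^m)=O_F+\fm^{m-1}$.
\item $\cG_s$ is defined over an extension $K_s/\breve F$ of degree $q^s$. For $s\ge1$, the coefficient of $t^q$ in $[\pi_0](t)$ is a uniformizer of $K_s$.
\end{itemize}
Consider the isogeny $\pi_0:\cG_s\to\cG_{s+1}$, which has degree $q$. Its kernel is not the canonical subgroup, because it is not defined over $K_s$. By the Newton polygon of $[\pi_0]$, its nonzero points have valuation $q^{-s}/(q^2-q)$. So the derivative of this isogeny has valuation $q^{-s-1}$.

\begin{lemma}\label{lem:GK}
For $\gamma\in B$, the locus where $\gamma$ is a homomorphism $\cG\to\cG_s$ is defined by an ideal of valuation
\[\lambda_s(\gamma)=\sum_{i\ge d+s}\min(1,q^{i-d-2s})\,\one_{\fm^i+\pi^{d+2s}O_F}(\gamma).\]
\end{lemma}

\begin{proof}
The case $s=0$ is the first result of Gross. By induction, it suffices to prove
\[\lambda_{s+1}(\gamma)=q^{-s-1}\quad(\gamma\in\fm^{d+s+1}\setminus\fm^{d+s+2}),\qquad\lambda_{s+1}(\pi_0\gamma)=\lambda_s(\gamma)+q^{-s-1}\quad(\gamma\in\fm^{d+s}).\]
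Let $\varpi$ be a uniformizer of $K_{s+1}$. In the first case, $\gamma$ is an isomorphism of special fibers. It does not lift modulo $\varpi^2$, because there the coefficient of $t^q$ in $[\pi_0]$ vanishes for $\cG$ but not for $\cG_{s+1}$.

In the second case, we may assume that $\gamma$ lifts modulo $\varpi^m$ and no further. Then $q\mid m$, so the thickening from $\varpi^m$ to $\varpi^{m+2}$ is square-zero. The obstruction to lifting $\gamma$ has $\varpi$-order $m$. The obstruction for $\pi_0\gamma$ is its image under $\Lie\cG_s\to\Lie\cG_{s+1}$, and so it has order $m+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hor}]
The statement does not depend on the form on $V^\flat$, nor on a common rescaling of the forms on $W$ and $W'$. It is unaffected by splitting off or adding a factor $\cG$ of $X_{\Lambda'}$. The projection of $\Lambda'$ to $V^\flat$ is cyclic modulo $\Lambda'\cap V^\flat$. We may therefore assume that $n=2$, $V=F\oplus B^-$ and $V'=F\oplus\sigma F$, where $\sigma$ is conjugation on $F$, and that
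\[\Lambda'=\{(\alpha,\sigma\beta):\ \alpha,\beta\in O_F,\ \alpha\equiv\beta\bmod\pi^j\}\]
for some $j\ge0$. For $x=(u,w)\in V$, put $\gamma=u-w\in B$. Then $\vol\Lambda'=q^{-j}$, $g_i=\min(1,q^{i-j})$, and
\[N_i=\{x:\ u\in O_F,\ \gamma\in\fm^i+\pi^jO_F\}.\]
By \eqref{eq:Bdual}, the projection of $\fm^i$ to $F$ is $\pi^{i-d+1}O_F$. So the condition $u\in O_F$ is automatic for $i\ge d-1$, and
\[\vol N_i=q^{-\min(i,j)-\max(0,\,i-d+1)}.\]
As an $O_0$-module, $X=X_{\Lambda'}$ is isogenous to $\cG^2$. Its Tate lattice consists of the pairs $(\alpha,\eta)\in O_F^2$ with $\alpha\equiv\bar\eta\bmod\pi^j$, and $\iota(\pi)$ acts by $(\pi,\bar\pi)$.

\emph{The case $j<d$.} Here $\vol N_i\le q^{-j}$ exactly when $i\ge j$, with equality for $j\le i<d$. Since $\eta\equiv\bar\eta\bmod\delta$, the map $(\alpha,\eta)\mapsto(\alpha,\pi^{-j}(\alpha-\eta))$ is an isomorphism $X\cong\cG^2$ of $O_0$-modules. By Gross, $x$ lifts modulo $\pi^m$ if and only if $x\in N_{j+m-1}$. This gives the formula for $\ell_{\Lambda'}$. The operator $\varepsilon$ is the derivative of $(\alpha,\eta)\mapsto(0,-\delta\eta)$. In the new coordinates, the nonzero entries of this map are $\delta\pi^{-j}$ and $-\delta$. So $e_{\Lambda'}=d-j$.

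\emph{The case $j\ge d$.} Put $r=\lceil(j-d)/2\rceil$ and $r'=\lfloor(j-d)/2\rfloor$. Here $\vol N_i\le q^{-j}$ exactly when $i\ge j-r$. Equality holds exactly when $i=j-r$ and $r\ne r'$.

The map $(\alpha,\eta)\mapsto(\alpha-\eta,\ \pi\alpha-\bar\pi\eta)$ sends the Tate lattice of $X$ into
\[(\delta O_0+\pi^jO_F)\oplus(\delta O_0+\pi^{j+1}O_F)=T_p\cG_{r'}\oplus T_p\cG_r.\]
Its determinant is $\delta$, so both the image and the target have index $q^{j+d}$ in $O_F^2$. Thus $X\cong\cG_{r'}\times\cG_r$ as $O_0$-modules, and
\[\ell_{\Lambda'}(x)=\min\bigl(\lambda_{r'}(\gamma),\lambda_r(\gamma\pi)\bigr).\]
Comparing the sums in Lemma \ref{lem:GK} term by term, we see that the minimum is $\lambda_r(\gamma\pi)$, and that it equals $\sum_{i\ge j-r}g_i\one_{N_i}(x)$.

In these coordinates, $\iota(\pi)$ has matrix $\left(\begin{smallmatrix}0&1\\-\pi_0&\Tr\pi\end{smallmatrix}\right)$. If $r=r'$, the entry $1$ is an isomorphism, and $e_{\Lambda'}=0$. Otherwise the off-diagonal entries of $\varepsilon$ have valuations $2-q^{-r}$ and $q^{-r}$, and its diagonal entries have valuation $1$. So $e_{\Lambda'}=q^{-r}=g_{j-r}$.
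\end{proof}

\subsection{The functional equation}
Keep the data of \eqref{eq:S}. For $x\in V\setminus V^\flat$, let $I_\pm(x)$ be the number $\Int_\bs(x_1,\dots,x_{n-1},x)$ with $s_n=\pm$.

\begin{theorem}\label{thm:geo}
The function $I_+$ is integrable, and on $V\setminus V^\flat$ we have
\[\widehat{I_+}+I_-=\sum_{\Lambda'\in\mathscr S}G_{\Lambda'^\sharp}.\]
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:decomp}. Closed points contribute nothing to $I_\pm$. By Proposition \ref{prop:vert}, curves contribute nothing to $\widehat{I_+}+I_-$.

Each $\Lambda'\in\mathscr S$ contributes $\ell_{\Lambda'}$ to $I_+$, and this function is integrable by Proposition \ref{prop:hor}. By \eqref{eq:Ndual}, $\widehat{\ell_{\Lambda'}}$ is the part of the sum $G_{\Lambda'^\sharp}$ in which $\vol N_i(\Lambda'^\sharp)\ge\vol\Lambda^\sharp$. Now apply Proposition \ref{prop:hor} to $X_{\Lambda'}^\vee=X_{\Lambda'^\sharp}$ and use \eqref{eq:Y}. The contribution of $\Lambda'$ to $I_-$ is the remaining part, in which $\vol N_i(\Lambda'^\sharp)<\vol\Lambda^\sharp$.
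\end{proof}

\section{Fourier transform: the analytic side}

\subsection{Local densities}\label{ss:dens}
For $k\ge0$, put $M_+=\Lambda\perp H^k$ and $M_-=M_+^\sharp=\Lambda^\sharp\perp(\delta H)^k$. Give $M_\pm$ the Haar measure of total mass $[\Lambda_\pm:\Lambda]$. Push forward the product measure on $\prod_iM_{s_i}$ by the Gram matrix map to $\Herm_n$. Let $A_\bs(T,q^{-2k})$ be its density at a nonsingular $T$, divided by $\Den(\Lambda,\Lambda)$. If all signs are $+$, this is $\Den(\Lambda\perp H^k,T)/\Den(\Lambda,\Lambda)$.

For $k=0$, the nonempty fibers of the Gram matrix map over nonsingular matrices are $\mathrm U(V')$-torsors. So if $T$ is the Gram matrix of a basis $v_1,\dots,v_n$ of $V'$, then
\begin{equation}\label{eq:count}
A_\bs(T,1)=\#\{\Lambda'\subset V':\ \Lambda'\cong\Lambda,\ v_i\in\Lambda'_{s_i}\text{ for all }i\}.
\end{equation}
If $T$ is the Gram matrix of a basis of $V$, then $A_\bs(T,1)=0$.

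For $b\in\Herm_n$, let $\nu(b)$ be the length of $(bO_F^n+O_F^n)/O_F^n$. It is locally constant. It is even, because the Jordan blocks of $b$ have determinants in $F_0$. Integrating first over the $e$-coordinates shows that $\psi(\tr b(m,m))$ has average $q^{-\nu(b)}$ over $m\in H^n$. The Fourier transform on $\Herm_n$ of our measure is therefore
\begin{equation}\label{eq:char}
\widetilde A_\bs(b)\,X^{\nu_\bs(b)/2},\qquad X=q^{-2k}.
\end{equation}
Here $\widetilde A_\bs$ is the transform for $k=0$, and $\nu_\bs(b)$ is the value of $\nu$ after the rows and columns of $b$ with $s_i=-$ are multiplied by $\delta$ and $\bar\delta$.

The measure is invariant under an open subgroup of $\GL_n(O_F)$ that is independent of $k$. So its density is constant on a fixed neighborhood of $T$, and it is recovered from \eqref{eq:char} by an integral over a fixed compact set of $b$. Thus $A_\bs(T,X)$ is a polynomial in $X$. We write $'$ for the operator $-2\frac d{dX}\big|_{X=1}$. For a basis $\bx$ of $V$ with Gram matrix $T$, we define
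\[\Den'_\bs(\bx)=A_\bs'(T).\]
This is a locally constant function of $\bx$.

\begin{lemma}\label{lem:suppan}
Let $L\subset V$ have basis $\bx$, and suppose that $\Den'_\bs(\bx)\ne0$.
\begin{enumerate}
\item If all signs are $+$, then $L$ has integral norm.
\item If $s_i=s_j=-$, then $(x_i,x_j)\in\pi^{-a}O_F$.
\item If all signs are $-$, then $\vol L<\vol\Lambda^\sharp$.
\end{enumerate}
\end{lemma}

\begin{proof}
For some $k$, the Gram matrix $T$ of $\bx$ is also that of a tuple in $\prod M_{s_i}$. This gives (1) and (2).

In (3) we have $T=g^*S^{-1}g+Q$. Here $S\in[\Lambda]$, the matrix $g$ is integral, and $Q$ has entries in $\delta O_F$ and diagonal entries in $\pi_0^dO_0$. Since $S$ is integral,
\[\det S\det T=\pm\det\begin{pmatrix}-S&g\\g^*&Q\end{pmatrix}\in O_0.\]
Hence $\vol L=|\det T|\le|\det S|^{-1}=\vol\Lambda^\sharp$.

Suppose that equality holds. Then $g$ is invertible over $O_F$, because $Q\equiv0\bmod\pi$. After a change of basis we may assume $g=1$. We have
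\[\det(1+SQ)\equiv1+\tr(SQ)\equiv1\bmod\pi_0^d,\]
so $\det(1+SQ)$ is a norm. Thus $T$ and $S$ define isometric hermitian spaces, a contradiction.
\end{proof}

\subsection{The functional equation}
For $\beta\in F_0^\times$, put $\beta^*=-1/(\beta\delta\bar\delta)$ and $c(\beta)=q^{d/2}|\beta|^{-1}$. Let $U$ be a hermitian space of dimension $m$, and let $\varphi$ be a Schwartz function on $U$. In our normalization, Weil's formula \cite[no.\ 14]{We} reads
\begin{equation}\label{eq:weil}
\int_U\sF\varphi(w)\,\psi(\beta h(w))\,dw=\gamma(\beta U)\,c(\beta)^m\int_U\varphi(w)\,\psi(\beta^*h(w))\,dw.
\end{equation}
The Weil index $\gamma$ is multiplicative, and it is trivial on hyperbolic planes. For a line, $\gamma(\beta W)=\chi(\beta)\gamma(W)$. In particular $\gamma(\beta W')=-\gamma(\beta W)$.

Keep the data of \eqref{eq:S}. For $x\in V\setminus V^\flat$, let $J_\pm(x)$ be the number $\Den'_\bs(x_1,\dots,x_{n-1},x)$ with $s_n=\pm$.

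\begin{theorem}\label{thm:an}
The function $J_+$ is integrable, and on $V\setminus V^\flat$ we have
\[\widehat{J_+}+J_-=\sum_{\Lambda'\in\mathscr S}G_{\Lambda'^\sharp}.\]
\end{theorem}

\begin{proof}
Let $T^\flat$ be the Gram matrix of $x_1,\dots,x_{n-1}$. For $x=u+w\in V^\flat\perp W$, the full Gram matrix depends only on $u$ and $t=h(w)$. Allow $t$ to be any element of $F_0^\times$, and write $A_\pm(u,t,X)$ for the density. For $X=q^{-2k}$, put
\[\Omega_\pm(u,\beta,X)=\int_{F_0}A_\pm(u,t,X)\psi(\beta t)\,dt.\]
We integrate first over the last vector, and use $\vol H=q^d$. This gives
\begin{equation}\label{eq:Omega}
\Omega_\pm(u,\beta,q^{-2k})=q^{\mp dk}\int d\mu_k(m)\int_{m^\perp}\one_{M_\pm}(u+w)\,\psi(\beta h(w))\,dw.
\end{equation}
Here $\mu_k$ is a finite measure, independent of $s_n$, on the set of tuples $m\in\prod_{i<n}M_{s_i}$ with Gram matrix $T^\flat$. The span of $m$ is identified with $V^\flat$, and $m^\perp$ is the sum of $W'$ and $k$ hyperbolic planes.

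By \eqref{eq:Omega}, $\Omega_\pm$ has bounded support in $u$ and is invariant under translation of $(u,\beta)$ by a lattice, uniformly in $k$. For fixed $(u,\beta)$ it is a polynomial in $X$. To see this, note that $\psi(\beta h(u))\Omega_\pm$ is a density in the entries of $T$ other than $T_{nn}$, and that its Fourier transform is \eqref{eq:char} restricted to $b_{nn}=\beta$. This density is locally constant uniformly in $k$, so the argument of \S\ref{ss:dens} applies.

We have $\sF\one_{M_+}=\vol(\Lambda)q^{dk}\one_{M_-}$. Applying \eqref{eq:weil} on $m^\perp$ in \eqref{eq:Omega}, we obtain
\begin{equation}\label{eq:FE}
\Omega_-(u,\beta,X)=\gamma(\beta W')\,c(\beta)\,X^{-d-\val\beta}\,\widehat\Omega_+(u,\beta^*,X),
\end{equation}
where the hat denotes $\vol(\Lambda)^{-1}$ times the Fourier transform in $u$. Differentiation gives
\begin{equation}\label{eq:FE'}
\Omega'_-(u,\beta)+\gamma(\beta W)c(\beta)\widehat{\Omega'_+}(u,\beta^*)=2(d+\val\beta)\,\Omega_-(u,\beta,1).
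\end{equation}

By \eqref{eq:FE}, for large $|\beta|$ each $\Omega'_\pm$ has the form $\chi(\beta)|\beta|^{-1}(\varphi_0(u)+\varphi_1(u)\val\beta)$, with $\varphi_0,\varphi_1$ Schwartz. The integral of $\chi(\beta)\psi(-\beta t)$ over a shell $\val\beta=j$ vanishes unless $j=-d-\val t$. Therefore
\begin{equation}\label{eq:inversion}
J_\pm(u+w)=\int_{F_0}\Omega'_\pm(u,\beta)\,\psi(-\beta h(w))\,d\beta,
\end{equation}
where the integral is summed shell by shell. The partial sums have a common compact support and are $O(1+|\val h(w)|)$. So $J_\pm$ is integrable, and \eqref{eq:inversion} holds as an identity of distributions on $V$. After pairing with a Schwartz function the integral converges absolutely, because \eqref{eq:weil} supplies another factor $|\beta|^{-1}$.

By \eqref{eq:weil}, the Fourier transform of $\psi(-\beta h(w))$ on $W$ is $\gamma(-\beta W)c(\beta)\psi(-\beta^*h(w))$. Now substitute $\beta^*$ for $\beta$, using
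\[d\beta^*=c(\beta)^2d\beta,\qquad c(\beta^*)=c(\beta)^{-1},\qquad\gamma(-\beta^*W)=\gamma(\beta W).\]
We find
\[\widehat{J_+}(u+w)=\int_{F_0}\gamma(\beta W)c(\beta)\widehat{\Omega'_+}(u,\beta^*)\,\psi(-\beta h(w))\,d\beta.\]
With \eqref{eq:FE'} and \eqref{eq:inversion}, this gives an identity of distributions
\begin{equation}\label{eq:error}
(\widehat{J_+}+J_-)(u+w)=\int_{F_0}2(d+\val\beta)\,\Omega_-(u,\beta,1)\,\psi(-\beta h(w))\,d\beta.
\end{equation}

It remains to evaluate the right side for $w\ne0$. The map $h$ sends the measure $dw'$ on $W'$ to $2\,dt$ on its image. So by \eqref{eq:count},
\[2\,\Omega_-(u,\beta,1)=\sum_{\Lambda'\in\mathscr S}\int_{W'}\one_{\Lambda'^\sharp}(u+w')\,\psi(\beta h(w'))\,dw'.\]
For $t\ne0$ and $j>\val t$, a direct computation gives
\[\int_{|\beta|\le q^j}(d+\val\beta)\,\psi(\beta t)\,d\beta=\sum_{i\le\val t}q^i.\]
Apply this to $t=h(w')-h(w)$, which is bounded away from zero as $w'$ varies. By \eqref{eq:Ki}, the right side of \eqref{eq:error} equals $\sum_{\Lambda'\in\mathscr S}G_{\Lambda'^\sharp}(u+w)$. Both sides are continuous on $V\setminus V^\flat$, so the identity holds there pointwise.
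\end{proof}

\section{Proof of the main theorems}

\subsection{A finiteness lemma}
For a vector $x\in V$ with $h(x)\ne0$ and a lattice $M\subset x^\perp$, write
\[M_u=M+O_F(u+x),\qquad u\in x^\perp/M.\]
These are exactly the lattices that meet $x^\perp$ in $M$ and project onto $O_Fx$.

\begin{lemma}\label{lem:finite}
Let $c$ be an isometry-invariant function on the lattices in $V$, supported on lattices of integral norm. Suppose that $\sum_uc(M_u)=0$ for all $x$ with $\val h(x)>a$ and all lattices $M\subset x^\perp$. Then $c(N)\ne0$ implies $h(N^\sharp)\subset\pi_0^{-a}O_0$. In particular, $c$ is supported on finitely many isometry classes.
\end{lemma}

\begin{proof}
Suppose that some lattice in the support violates the conclusion. The lattices of the same volume in the support form finitely many classes. Among them, choose $N$ and $y\in N^\sharp$ with $\val h(y)$ minimal. Then $\val h(y)<-a$, and $y$ is primitive in $N^\sharp$. Put $x=y/h(y)$ and $M=N\cap x^\perp$, so that $N=M_{u_0}$ for some $u_0$. It suffices to show that $c(M_u)\neq0$ implies $M_u\cong N$. For then $\sum_uc(M_u)$ is a positive multiple of $c(N)$, a contradiction.

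All the $M_u$ have the same volume, and
\[M_u^\sharp=\{v+\alpha y:\ v\in M^\sharp,\ \alpha+(v,u)\in O_F\}.\]
Suppose that $c(M_u)\ne0$. By minimality, $h(M_u^\sharp)\subset h(y)O_0$. That is, $h(v)/h(y)+\Nm\alpha\in O_0$ for all $v$ and $\alpha$ as above. The same holds for $u_0$. Varying $\alpha$ in its coset, we get $(v,u_0)\in\delta^{-1}O_F$. So $u_0$ has order $\pi^j$ modulo $M$, with $j\le d$. We also get
\[\Nm(v,u)\equiv\Nm(v,u_0)\bmod O_0\qquad\text{for all }v\in M^\sharp.\]
Thus $u$ and $u_0$ have the same annihilator in $M^\sharp$, and we may take $u=\zeta u_0$ with $\zeta\in O_F^\times$. If $j=0$ we are done. Otherwise, choose $v$ such that $(v,u_0)$ generates $\pi^{-j}O_F$. This gives $\Nm\zeta\equiv1\bmod\pi_0^j$.

By \cite[V, \S3]{Se}, the norm is injective on the graded pieces of index less than $d-1$ of the unit filtration, and it maps $1+\pi^dO_F$ onto $1+\pi_0^dO_0$. Using the first fact if $j<d$ and the second if $j=d$, we may change $\zeta$ modulo $\pi^j$ so that $\Nm\zeta=1$. The isometry that acts by $\zeta$ on $x^\perp$ and fixes $x$ then carries $N$ to $M_u$.

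The last assertion follows because the bound on $h(N^\sharp)$ bounds $\vol N$ from below.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:mixed}}
Put $\Delta_\bs=\Int_\bs-\Den'_\bs$. It is locally constant on the set of bases, and invariant under simultaneous permutations of the vectors and the signs. Theorems \ref{thm:geo} and \ref{thm:an} give the following rule.
\begin{enumerate}
\item[(R)] Suppose that $s_i=+$, and let $\bs'$ be obtained by changing $s_i$ to $-$. If the $x_j$ with $j\ne i$ span a nondegenerate hyperplane, then $\Delta_{\bs'}=-\widehat{\Delta_\bs}$ as functions of $x_i$ off that hyperplane.
\end{enumerate}
When all signs are $+$, the value $\Delta_\bs(\bx)$ depends only on the isometry class of the lattice $L$ spanned by $\bx$. We write it as $\Delta(L)$. By Lemmas \ref{lem:suppgeo} and \ref{lem:suppan}, it vanishes unless $L$ has integral norm. M\"obius inversion gives
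\[\Delta(L)=\sum_{N\supset L}c(N),\]
where $c$ is isometry-invariant and supported on lattices of integral norm.

\emph{Step 1: $c$ is supported on finitely many classes.} Let $h(x)\neq0$ and $\val h(x)>a$. Put $y=x/h(x)$, and let $L^\flat$ be a lattice in $V^\flat=x^\perp$. The function $f(v)=\Delta(L^\flat+O_Fv)$ is integrable and $O_F^\times$-invariant. By (R) and part (2) of Lemmas \ref{lem:suppgeo} and \ref{lem:suppan}, we have $\widehat f(y)=\widehat f(\pi^{-1}y)=0$.

Up to a constant, the restriction of $\widehat f$ to $W=Fx$ is the Fourier transform of the radial function $w\mapsto\int_{V^\flat}f(u+w)\,du$. Expand this function in indicator functions of lattices of $W$. The difference $\widehat f(y)-\widehat f(\pi^{-1}y)$ is a nonzero multiple of the coefficient of $\one_{O_Fx}$. Hence
\[0=\int_{V^\flat}\bigl(f(u+x)-f(u+\pi^{-1}x)\bigr)\,du=\sum_{L^\flat\subset M\subset V^\flat}\vol(M)\sum_{u\in V^\flat/M}c(M_u).\]
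This holds for every $L^\flat$, so each inner sum vanishes by M\"obius inversion. Now apply Lemma \ref{lem:finite}.

\emph{Step 2: a formula for every $\Delta_\bs$.} We claim that
\begin{equation}\label{eq:coherent}
\Delta_\bs(\bx)=\sum_{N\subset V}c(N)\Bigl(-\frac{\vol N}{\vol\Lambda}\Bigr)^{|\bs|}\prod_{i=1}^n\one_{N_{s_i}}(x_i).
\end{equation}
This holds when $|\bs|=0$. Fix $n-1$ of the vectors, spanning a nondegenerate hyperplane. By Step 1 and \S\ref{ss:not}, only finitely many $N$ then contribute, so the right side also satisfies (R). Hence if \eqref{eq:coherent} holds for $\bs$, it holds for $\bs'$ on a dense set of bases. By local constancy it holds on all bases. The claim follows by induction on $|\bs|$.

\emph{Step 3: comparison of volumes.} Take all signs equal to $-$. By part (3) of Lemmas \ref{lem:suppgeo} and \ref{lem:suppan}, equation \eqref{eq:coherent} gives
\[\sum_{N:\,N^\sharp\supset L}c(N)\vol(N)^n=0\qquad\text{whenever }\vol L\ge\vol\Lambda^\sharp.\]
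The condition on $L$ passes to larger lattices. So M\"obius inversion gives $c(N)=0$ whenever $\vol N\le\vol\Lambda$. Thus $c$ is supported on $\mathscr C(\Lambda)$, and
\[\Int_\Lambda(L)=\Den'_\Lambda(L)+\sum_{N\in\mathscr C(\Lambda)}c(N)\Den_N(L).\]
By Lemma \ref{lem:suppgeo}(1), the left side vanishes for $L\in\mathscr C(\Lambda)$. Hence the $c(N)$ solve the system of Definition \ref{def:pDen}, and $c(N)=c_N$. This proves Theorem \ref{thm:main}, and \eqref{eq:coherent} is Theorem \ref{thm:mixed}.\qed

\begin{remark}\label{rem:HLSY}
Repeat Step 3 with part (2) of the two lemmas in place of part (3). This shows that $c_N\ne0$ implies $\pi^aN^\sharp\subset N$. Suppose that $\Lambda$ is unimodular and $p$ is odd, so that $d=1$ and we may take $a=0$. Then $c_N\ne0$ implies $\pi N\subset N^\sharp\subsetneq N$. That is, $N$ is the dual of a vertex lattice of positive type. The equations $\pDen_\Lambda(N)=0$ for these $N$ are the ones that define the coefficients in \cite{HLSY}. So Theorem \ref{thm:main} specializes to \cite[Theorem 1.3]{HLSY}.
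\end{remark}

\subsection{Proof of Corollary \ref{cor:closed}}
Write $\Den'_\Lambda(L)=\sum_{N\supset L}P_\Lambda(N)$. Definition \ref{def:pDen} says that $c_N=-P_\Lambda(N)$ for $N\in\mathscr C(\Lambda)$. So Theorem \ref{thm:main} reads
\[\Int_\Lambda(L)=\sum_{N\supset L,\ \vol N\le\vol\Lambda}P_\Lambda(N).\]
Multiplying the forms on $V$ and $V'$ by $\pi_0^j$, with $j\ge0$, only rescales the polarization. It therefore leaves $\Int_\Lambda(L)$ unchanged. We let $j$ tend to infinity on the right side.

Take all signs equal to $+$, and drop $\bs$ from the notation of \S\ref{ss:dens}. By \eqref{eq:char}, the rescaled derived density of a lattice $N\subset V$ is
\[-\int\widetilde A(b)\,\nu(\pi_0^{-j}b)\,\psi(-\tr bT_N)\,db.\]
The integral is taken over a large lattice in $\Herm_n$ that does not depend on $j$. We may subtract the constant $2nj$ from $\nu(\pi_0^{-j}b)$, because $A(T_N,1)=0$. The difference tends monotonically to $-2\val(\det b)$, which is locally integrable. So the limit is $(\mathcal KA)(T_N)$, where $A=A(\cdot,1)$ and $\mathcal K$ is the Fourier multiplier $2\val(\det b)$.

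The substitutions $T\mapsto g^*Tg$, for $g\in\GL_n(F)$, commute with $\mathcal K$ up to adding to $\mathcal K$ a multiple of the identity. Such multiples contribute nothing here, since $A$ vanishes on the Gram matrices of $V$. Hence M\"obius inversion commutes with $\mathcal K$. By \eqref{eq:count}, the M\"obius inverse of $A$ is $\one_{[\Lambda]}$. So $P_\Lambda(N)$ tends to $(\mathcal K\one_{[\Lambda]})(T_N)$, which gives the stated formula.\qed

\end{document}
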